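\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\P}{{\mathcal P}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\C\mathbb P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Volumes of ribbon concordant knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gordon asked in 1981 whether a ribbon concordance $J\le K$ forces
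$\vol(J)\le\vol(K)$. We show that it does, for arbitrary $K$, whenever
$J$ is alternating, positive or fibered. The proof computes a Bloch
invariant from two different chains, after using Galois conjugation to
extend a representation over part of a cover of the concordance.

We also prove the inequality for arbitrary $J$ and $K$ when the
concordance has a single band, and give two further sufficient
conditions. The question is not answered in full generality.
\end{abstract}
\maketitle

\section{Introduction}

Let $J$ and $K$ be knots in $S^3$. One writes $J\le K$ if there is a
ribbon concordance between them, that is, if $K$ is obtained from the
split union of $J$ and an $n$-component unlink by $n$ band moves (see
sect.~\ref{ribbon}). Let $\vol(K)$ be the total volume of the
hyperbolic pieces in the torus decomposition of the exterior $X_K$.
Then $\vol(K)=v_3\|X_K\|$, where $\|X_K\|$ is the simplicial volume and
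$v_3$ is the volume of the regular ideal tetrahedron
\cite{gromov,soma,thurston}. Gordon \cite[Question 6.4]{gordon} asked
whether $J\le K$ implies $\vol(J)\le\vol(K)$.

\begin{theorem}\label{main}
Suppose $J$ is fibered or homogeneous; the latter holds if $J$ is
alternating or positive. Then $\vol(J)\le\vol(K)$ for every knot $K$
with $J\le K$.
\end{theorem}

Nothing is assumed about $K$ or the concordance, and $J$ need not be
hyperbolic. The closest earlier results known to us concern fibered
knots. Agol and Ren \cite{agol-ren} proved the inequality when both
knots are fibered. For fibered $J$ and arbitrary $K$, Baldwin,
Hanselman and Sivek \cite{bhs} bounded $\vol(J)$ in terms of the genus
and arc index of $K$.

Recall that a group is \emph{PTFA} if it has a finite normal series
with torsion free abelian quotients, and \emph{locally free} if its
finitely generated subgroups are free. Theorem \ref{main} will be
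deduced from the following.

\begin{theorem}\label{group}
Suppose $\pi_1(X_J)$ has a locally free normal subgroup with PTFA
quotient. Then $J\le K$ implies $\vol(J)\le\vol(K)$.
\end{theorem}

We express volumes through the Bloch invariant of Neumann and Yang
\cite{neumann-yang}. They
attach to a representation of a 3-manifold group in $\PGL(2,\C)$ an
element of the pre-Bloch group, which can be computed from any cycle
representing the fundamental class. Their construction is algebraic,
so it applies equally to all Galois conjugates of the representation.
Now the fundamental classes of $X_J$ and $X_K$ agree in the exterior of
the concordance. If the holonomy of $J$ extended over this exterior,
then an efficient cycle on $X_K$ would compute the Bloch invariant of
$J$, and the inequality would follow.

Extending a representation means solving a system of equations. A
theorem of Gerstenhaber and Rothaus \cite{gr} solves it in any compact
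connected Lie group, as Gordon observed, but says nothing about
$\PGL(2,\C)$. However, solvability is unaffected by automorphisms of
$\C$, and a generic representation of a \emph{free} group is Galois
conjugate to a unitary one. We therefore pass through infinite cyclic
covers until the holonomy factors through a free group, and perturb it
there. The fundamental cycles are replaced on the way by chains with
relatively small boundary, which costs nothing in the limit.

For hyperbolic $J$ one can sometimes do without covers.

\begin{theorem}\label{su2}
Suppose $J$ is hyperbolic and a canonical curve of its
$\SL(2,\C)$-character variety contains an arc of characters of
$\SU(2)$-representations. Then $J\le K$ implies $\vol(J)\le\vol(K)$.
\end{theorem}

Chinburg, Reid and Stover \cite{crs} conjecture that every hyperbolic
knot has this property. For arbitrary knots we need a hypothesis on
the concordance.

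\begin{theorem}\label{any}
Let $J\le K$ be a ribbon concordance between any two knots, with
exterior $C$. Then $\vol(J)\le\vol(K)$ in each of the following cases:
\begin{enumerate}
\item the concordance has one band;
\item $\pi_1(C)$ is residually finite and the second $L^2$-Betti
number of $C$ vanishes.
\end{enumerate}
\end{theorem}

These theorems fall short of a complete answer to Gordon's question.
Section \ref{examples} gives an application and shows where Theorem
\ref{group} stops applying. Section \ref{appendix} is an appendix
containing a lemma on checkerboard surfaces.

Galois conjugates of $\SU(2)$-representations with non-zero volume are
used by Mares, Nozaki and Taniguchi \cite{mnt} to study homology
cobordism. Long pieces of an infinite cyclic cover are used in
\cite{agol-ren}, and iterated cyclic covers of a pair of 2-complexes
go back to Howie \cite{howie1}.

\section{Preliminaries}

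Throughout, $X=X_J$ and $\Gamma=\pi_1(X)$. Chains are singular chains
with real coefficients, and $\|a\|$ is the $\ell^1$-norm of a chain
$a$.

\subsection{Ribbon concordances and nonsingular pairs}\label{ribbon}
A ribbon concordance $J\le K$ is a smooth annulus in $S^3\times[0,1]$
from $J\times\{0\}$ to $K\times\{1\}$ on which the second coordinate is
a Morse function without local maxima. It has $n$ saddles (bands) and
$n$ minima, for some $n$. Its exterior $C$ has boundary
$X\cup(T^2\times I)\cup X_K$ and satisfies $H_*(C,X;\Z)=0$. Up to
homotopy equivalence rel $X$, the space $C$ is obtained from $X$ by
attaching $n$ one-cells and $n$ two-cells, and $\Gamma\to\pi_1(C)$ is
injective \cite{gordon}. We use this cell complex in place of $C$ when
convenient.

\begin{definition}
A CW pair $(W,Y)$ is \emph{nonsingular} if $W-Y$ consists of cells of
dimension at most $2$ and $H_2(W,Y;\Q)=0$. Neither space need be
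connected.
\end{definition}

Thus $(C,X)$ is nonsingular.

\begin{lemma}\label{pairs}
Let $(W,Y)$ be nonsingular.
\begin{enumerate}
\item $(W',W'\cap Y)$ is nonsingular for each subcomplex $W'\subset W$.
\item Each $\Z$-cover $(\widetilde W,\widetilde Y)$ of $(W,Y)$ is
nonsingular.
\item If $W$ is finite, each class in $H^1(Y;\Z)$ has a positive
multiple that extends to $W$.
\item If $W$ is finite, each flat bundle over $Y$ with holonomy in a
compact connected Lie group $L$ extends to a flat $L$-bundle over $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonsingularity says that the relative cellular boundary map
$\partial_2$ is injective. This property passes to subcomplexes. In a
$\Z$-cover the relative chain groups are free
$\Q[t^{\pm1}]$-modules. A non-zero 2-cycle, divided by the largest
possible power of $t-1$, would project to a non-zero 2-cycle of
$(W,Y)$. This proves (1) and (2). Part (3) holds because
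$H^2(W,Y;\Z)$ is finite.

For (4) we must label the new 1-cells by elements of $L$ so as to
satisfy one equation for each of the $m$ new 2-cells. The matrix of
exponent sums of the unknowns is that of $\partial_2$, so it has rank
$m$. Select $m$ unknowns giving a non-zero minor and set the others
equal to $1$. The theorem of \cite{gr} states that $m$ equations in
$m$ unknowns, with coefficients in $L$ and with non-zero determinant
of exponent sums, have a solution in $L$.
\end{proof}

\subsection{The Bloch invariant of a chain}\label{bloch}
Let $\P(\C)$ be the pre-Bloch group, as in \cite{neumann-yang}. Assign
to a 4-tuple of points of $\CP^1$ the class $[z]\in\P(\C)$ of its
cross ratio, or $0$ if the points are not distinct. This assignment
is alternating and $\PGL(2,\C)$-invariant, and by the five term
relation it vanishes on the boundary of any 5-tuple. The Bloch--Wigner
dilogarithm defines a homomorphism $D_2\colon\P(\C)\to\R$. The number
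$D_2(z)$ is the signed volume of the ideal simplex with parameter $z$.
It is continuous on $\C-\{0,1\}$, and $|D_2(z)|\le v_3$.

Let $E$ be a flat $\CP^1$-bundle over a space $Y$, with holonomy in
$\PGL(2,\C)$. A \emph{marking} is a choice of one point in each fiber,
with no requirement of continuity. The bundle is trivial over any
singular 3-simplex, so the marked points over its vertices give a
4-tuple in $\CP^1$, up to $\PGL(2,\C)$. Extending linearly, we obtain
$$\beta\colon C_3(Y)\to\P(\C)\otimes\R,\qquad\beta\circ\partial=0.$$
Put $\vol(a)=D_2\beta(a)$. We call $a$ \emph{nondegenerate} if each of
its simplices gives four distinct points.

If $a$ is a 3-chain in a space $W$, not necessarily a cycle, put
$$\|a\|_W=\inf\{\|a+\partial b\|:b\in C_4(W)\}.$$
Suppose $Y\subset W$ and $E$ extends to a flat bundle over $W$. Extend
the marking arbitrarily. For $a\in C_3(Y)$ we have
$\beta(a)=\beta(a+\partial b)$, and hence
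\begin{equation}\label{bound}
|\vol(a)|\le v_3\|a\|_W.
\end{equation}
Our task is to prove (\ref{bound}) for bundles that are not known to
extend.

\subsection{Fundamental cycles}
We use two standard facts. First, a compact oriented 3-manifold $M$
bounded by tori has, for each $\delta>0$, a relative fundamental cycle
$a$ with $\|a\|\le\|M\|+\delta$ and $\|\partial a\|\le\delta$
\cite[\S6.5]{thurston}, \cite{gromov}. Second, in a connected complex
with amenable fundamental group there is a constant $c$ such that each
null-homologous 2-cycle $u$ bounds a chain of norm at most $c\|u\|$
\cite{mm}.

\begin{lemma}\label{upper}
Let $U$ be a compact 3-manifold in the interior of $X$, bounded by
tori, such that $V=\overline{X-U}$ has simplicial volume zero. There
is a constant $c$ such that each fundamental cycle $a$ of $U$
satisfies $\|a\|_C\le\|X_K\|+c\|\partial a\|$.
\end{lemma}

\begin{proof}
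Choose a fundamental cycle $a'$ of $V$ with $\|a'\|\le\delta$, so that
$\|\partial a'\|\le4\delta$. Choose a fundamental cycle $a''$ of $X_K$
with $\|a''\|\le\|X_K\|+\delta$ and $\|\partial a''\|\le\delta$. With
the natural orientations, $\partial(a+a'-a'')$ is a null-homologous
cycle in $\partial U\sqcup(T^2\times I)$. It therefore bounds a chain
$e$ with $\|e\|\le c(\|\partial a\|+5\delta)$. The cycle $a+a'-a''-e$
bounds in $C$, since $H_3(C)=0$. Thus
$\|a\|_C\le\|a'\|+\|a''\|+\|e\|$. Let $\delta\to0$.
\end{proof}

From now on, unless stated otherwise, $U$ is the union of the
hyperbolic pieces of $X$, shrunk slightly so that they are disjoint
and miss $\partial X$. Then $V$ is a graph manifold and Lemma
\ref{upper} applies. We write $E$ for the flat bundle over $U$ given
by the holonomies of the complete hyperbolic structures.

\begin{proposition}\label{reduction}
Suppose $|\vol(a)|\le v_3\|a\|_C$ for every marking of $E$ and every
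nondegenerate chain $a$ in $U$. Then $\vol(J)\le\vol(K)$.
\end{proposition}

\begin{proof}
Take a fundamental cycle $a$ of $U$ with $\|\partial a\|$ small. Its
simplices and their faces form a finite $\Delta$-complex with a map to
$U$. Subdivide barycentrically, which multiplies $\|\partial a\|$ by
at most $6$. Then homotope the map, keeping boundary simplices in
$\partial U$, to be injective on vertices. Each simplex now has four
distinct vertices, so $a$ is nondegenerate for a generic marking $s$.

Let $s_0$ be a marking which over $\partial U$ selects the fixed point
of the cusp group. For $s_0$ the map $\beta$ vanishes on simplices in
$\partial U$, so $\beta(a)$ depends only on the relative homology
class of $a$. Computed from a triangulation, it is the sum of the
Bloch invariants of the hyperbolic pieces, and its volume is $\vol(J)$
\cite[Lemma 4.2 and its proof]{neumann-yang}. Now mark the two ends of
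$U\times I$ by $s_0$ and $s$, and apply $\beta\circ\partial=0$ to the
prism on $a$. The prism on $\partial a$ has three simplices for each
triangle. Hence, for the marking $s$,
$$\vol(J)-3v_3\|\partial a\|\le\vol(a)\le v_3\|a\|_C
\le\vol(K)+cv_3\|\partial a\|.$$
Since $\|\partial a\|$ can be arbitrarily small, the result follows.
\end{proof}

\section{Galois conjugates}\label{galois}

Triangulate $X$ with $U$ and $V$ as subcomplexes.

\begin{definition}
A simplicial map $f\colon Y\to X$ is \emph{good} if (\ref{bound})
holds for every simplicial map $g\colon Y'\to Y$, every nonsingular
pair $(W,Y')$, every marking of the pull-back of $E$ to
$(fg)^{-1}(U)$, and every nondegenerate chain $a$ in $(fg)^{-1}(U)$.
We also say that $Y$ is good.
\end{definition}

Anything that maps simplicially to a good complex is good. The chains
$a$ and $b$ in the definition of $\|a\|_W$ have compact support, so by
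Lemma \ref{pairs}(1) it suffices to test finite $W$. In particular,
$Y$ is good if all its finite subcomplexes are. By Proposition
\ref{reduction}, Gordon's inequality holds if $X$ itself is good.

\begin{proposition}\label{free}
Let $f\colon Y\to X$ be simplicial. Suppose that the fundamental group
of each component of $f^{-1}(U)$ has free image in $\Gamma$, and that
of each component of $f^{-1}(\partial U)$ has trivial image. Then $f$
is good.
\end{proposition}

\begin{proof}
The hypotheses pass to $fg$, so we may take $Y'=Y$, with $W$ finite.
Let $U_1,\dots,U_k$ be the components of $f^{-1}(U)$, and let $F_j$ be
the image of $\pi_1(U_j)$ in $\Gamma$. The pieces of $X$ are
$\pi_1$-injective, so the holonomy over $U_j$ factors through the
finitely generated free group $F_j$. After choosing bases, these
holonomies together form a point $\rho\in\PGL(2,\C)^r$.

Every $\rho'\in\PGL(2,\C)^r$ likewise defines a flat bundle
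$E_{\rho'}$ over $f^{-1}(U)$. A marking of it consists of equivariant
maps to $\CP^1$ from the $F_j$-covers of the $U_j$. Fix a set of orbit
representatives in these covers, and mark $E_{\rho'}$ by keeping the
given values at these points. We obtain a number $\vol_{\rho'}(a)$.
It is continuous at $\rho'=\rho$, because $a$ is nondegenerate.

Call $\rho'$ \emph{generic} if it lies on no proper subvariety of
$\PGL_2^r$ defined over $\Q$. Generic points are dense. Since
$\PGL_2^r$ is irreducible, any two of them are related by an
automorphism of $\C$. The connected Lie group $\PSU(2)^r$ is Zariski
dense, so it meets each of the countably many subvarieties in a set of
Haar measure zero. It thus contains a generic point.

Now let $\rho'$ be generic, and choose $\tau\in\Aut(\C)$ with
$\tau\rho'\in\PSU(2)^r$. The unitary bundle $E_{\tau\rho'}$ is trivial
over each component of $f^{-1}(\partial U)$. Gluing it to the trivial
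bundle over $f^{-1}(V)$ extends it to $Y$. It then extends to $W$, by
Lemma \ref{pairs}(4). Applying $\tau^{-1}$ to the holonomy, we find
that $E_{\rho'}$ extends to $W$. Hence
$|\vol_{\rho'}(a)|\le v_3\|a\|_W$. Let $\rho'$ tend to $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{su2}]
Here $U$ is $X$ with a collar removed. Let
$\rho\colon\Gamma\to\SL(2,\C)$ be a lift of the holonomy whose
character lies on the given curve. (If the curve belongs to the other
orientation, conjugate it.) This irreducible curve is defined over
$\overline\Q$. All but countably many of its points are non-algebraic,
and $\Aut(\C/\overline\Q)$ permutes these transitively. One of them
lies on the given arc.

The representation $\rho$ is a limit of irreducible representations
$\rho'$ with non-algebraic characters on the curve. Each such $\rho'$
has a Galois conjugate with the character of a unitary representation,
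and this conjugate is then equivalent to a unitary representation. So
$\rho'$ extends over $C$ by Lemma \ref{pairs}(4). As above,
(\ref{bound}) holds for $\rho'$, and by continuity for $\rho$. Apply
Proposition \ref{reduction}.
\end{proof}

\section{Descent along cyclic covers}\label{descent}

\begin{proposition}\label{ptfa}
Let $Y\to X$ be simplicial and let $\widehat Y\to Y$ be a regular
cover with PTFA covering group. If $\widehat Y$ is good, then so is
$Y$.
\end{proposition}

\begin{proof}
Suppose first that the covering group is $\Z$. Let $g\colon Y'\to Y$,
a finite nonsingular pair $(W,Y')$, a marking and a chain $a$ be given
as in the definition. The cover determines a class in $H^1(Y';\Z)$, a
positive multiple of which extends to $W$. Let
$(\widetilde W,\widetilde Y')$ be the corresponding $\Z$-cover, with
generating deck transformation $t$. It is nonsingular. Moreover
$\widetilde Y'$ is a disjoint union of copies of the pull-back of
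$\widehat Y$, so it maps to $\widehat Y$. We pull back the marking.

Let $b\in C_4(W)$ and put $u=a+\partial b$. Lift each simplex of $a$,
$b$ and $u$, to get chains $\tilde a$, $\tilde b$ and $\tilde u$. The
chain $\tilde a+\partial\tilde b-\tilde u$ projects to zero, so it
equals $(1-t)e$ for some finite chain $e$. With
$\sigma=1+t+\dots+t^{m-1}$ we get
$$\sigma\tilde a+\partial(\sigma\tilde b)=\sigma\tilde u+(1-t^m)e.$$
The chain $\sigma\tilde a$ is nondegenerate, and
$\beta(\sigma\tilde a)=m\beta(a)$. Since $\widehat Y$ is good,
$$m|\vol(a)|\le v_3\|\sigma\tilde a\|_{\widetilde W}
\le v_3\bigl(m\|u\|+2\|e\|\bigr).$$
Divide by $m$, let $m\to\infty$, and take the infimum over $b$. This
gives (\ref{bound}).

Repeating the argument deals with the covering group $\Z^r$. If the
group is torsion free abelian, then over each finite subcomplex of $Y$
the cover contains a $\Z^r$-cover for some $r$. Each finite subcomplex
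is therefore good, and so is $Y$. The general case follows by
induction along the normal series.
\end{proof}

\begin{corollary}\label{covers}
Suppose a subgroup $A\subset\Gamma$ has a locally free normal subgroup
$N$ with $A/N$ PTFA. Then the cover of $X$ corresponding to $A$ is
good.
\end{corollary}

\begin{proof}
By Proposition \ref{ptfa} it suffices to show that each finite
connected subcomplex $Y$ of the cover corresponding to $N$ is good.
The image $F$ of $\pi_1(Y)$ in $\Gamma$ is free. The preimage of
$\partial U$ in $Y$ has finitely many components. Their fundamental
groups have abelian, hence cyclic, images in $F$.

The derived subgroups $F^{(k)}$ have trivial intersection, and
$F/F^{(k)}$ is PTFA, in particular torsion free. So for large $k$ each
of these cyclic groups meets $F^{(k)}$ trivially. The
$F/F^{(k)}$-cover of $Y$ then satisfies the hypotheses of Proposition
\ref{free}. By Proposition \ref{ptfa}, $Y$ is good.
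\end{proof}

The case $A=\Gamma$, together with Proposition \ref{reduction}, proves
Theorem \ref{group}.

\section{Completion of Proof of Theorem \ref{main}}\label{homog}

The commutator subgroup $\Gamma'$ of a fibered knot group is free, so
Theorem \ref{group} applies to fibered knots.

A diagram is \emph{homogeneous} if in each block of its Seifert graph
all crossings have the same sign. A knot is homogeneous if it has such
a diagram. We need the following results of Cromwell \cite{cromwell},
which extend those of Murasugi and Crowell. Alternating and positive
diagrams are homogeneous. For a homogeneous knot diagram, Seifert's
algorithm gives a surface $R$ with nonsingular Seifert matrix, and $R$
is an iterated Murasugi sum of \emph{block surfaces}. A block surface
is made from a connected bipartite graph in $S^2$ without cut vertices
by placing a disc at each vertex and a half-twisted band along each
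edge, all twists having the same handedness.

\begin{proposition}\label{locfree}
If $J$ is homogeneous, the kernel $N$ of
$\Gamma'\to H_1(\Gamma';\Q)$ is locally free.
\end{proposition}

Since $\Gamma/N$ is PTFA, this will finish the proof of Theorem
\ref{main}. The argument is a homotopy version of Gabai's disc
decompositions \cite{gabai1,gabai2}.

Call a CW pair $(Z,B)$ \emph{thin} if each finite subcomplex of $Z$ is
carried into $B\cup Z^{(1)}$ by some cellular map $Z\to Z$ homotopic
to the identity rel $B$. By cellular approximation, this depends only
on the homotopy type of $Z$ rel $B$. Disjoint unions of thin pairs are
thin.

\begin{lemma}\label{glue}
Let $Z=Z_1\cup Z_2$ be a union of subcomplexes. If $(Z_1,Z_1\cap B)$
and $(Z_2,Z_2\cap(B\cup Z_1))$ are thin, then $(Z,B)$ is thin.
\end{lemma}

\begin{proof}
A deformation of $Z_2$, extended by the identity, carries a given
finite subcomplex to a compact subset of $B\cup Z_1\cup Z^{(1)}$. A
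deformation of $Z_1$ then carries the part lying in $Z_1$ into
$B\cup Z^{(1)}$. This second deformation extends to a deformation of
$Z$ rel $B$ that ends in a cellular map, and such a map preserves
$B\cup Z^{(1)}$.
\end{proof}

For a connected oriented surface $R\subset S^3$ with boundary, let
$Y(R)$ be the complement of an open regular neighborhood. Let
$R^+\subset\partial Y(R)$ be the copy of $R$ on the positive side. We
call $R$ \emph{thin} if the universal abelian cover of $Y(R)$ and the
preimage of $R^+$ form a thin pair. Block surfaces are thin, by Lemma
\ref{block} of the appendix.

\begin{lemma}\label{murasugi}
A Murasugi sum of thin surfaces is thin.
\end{lemma}

\begin{proof}
Let $R=R_1\cup_DR_2$, where $D$ is a polygon in a sphere that divides
$S^3$ into balls $B_1\supset R_1$ and $B_2\supset R_2$. Number the
balls so that the positive side of $D$ faces $B_1$. The sphere meets
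$Y(R)$ in a disc $D'$, which cuts $Y(R)$ into two parts
$Y_i\subset B_i$.

The manifold $Y(R_i)$ is $Y_i$ with a ball attached along $D'$. For
$i=1$, the surface $R_1^+=R^+\cap Y_1$ already lies in $Y_1$. For
$i=2$, collapsing the ball takes the positive side of $D$ to $D'$.
Thus there are equivalences of pairs
$$(Y_1,R^+\cap Y_1)\simeq(Y(R_1),R_1^+),\qquad
(Y_2,(R^+\cap Y_2)\cup D')\simeq(Y(R_2),R_2^+).$$
We have $H_1(Y(R))=H_1(Y_1)\oplus H_1(Y_2)$. So in the universal
abelian cover of $Y(R)$, the preimage $Z_i$ of $Y_i$ is a disjoint
union of universal abelian covers of $Y_i$. Apply Lemma \ref{glue}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{locfree}]
The Seifert surface $R$ above is thin. The infinite cyclic cover of
$X$ is a chain of copies of $Y(R)$. Since the Seifert matrix is
nonsingular, both maps $H_1(R;\Q)\to H_1(Y(R);\Q)$ are isomorphisms.
By Mayer--Vietoris, so is $H_1(Y(R);\Q)\to H_1(\Gamma';\Q)$. Also
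$H_1(Y(R);\Z)$ is free abelian.

It follows that the cover $Z$ of $X$ corresponding to $N$ is a chain
of layers $Z_j$, $j\in\Z$, each a disjoint union of universal abelian
covers of $Y(R)$. Number them so that $S_j=Z_{j-1}\cap Z_j$ is the
preimage of $R^+$ in $Z_j$. Each pair $(Z_j,S_j)$ is thin. So is
$(S_j,\emptyset)$, since each component of $S_j$ is a surface with
boundary. Start from $S_{-m}$ and add $Z_{-m},\dots,Z_m$ in turn. By
Lemma \ref{glue} the union of these layers is thin rel $\emptyset$.
Hence every map from a finite complex to $Z$ is homotopic to a map
into $Z^{(1)}$.

A finitely generated subgroup $A\subset N$ is finitely presented, by
Scott's theorem \cite{scott}. Applying the above to a presentation
complex, we see that the inclusion $A\to N$ factors through a free
group. Thus $A$ is free.
\end{proof}

\section{Generalizations: Arbitrary Knots}\label{general}

We now prove Theorem \ref{any}. Put $G=\pi_1(C)$, and regard $C$ as
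$X$ with cells attached.

\begin{proof}[Proof of Theorem \ref{any}(2)]
Every knot exterior is virtually fibered, by work of Agol, Wise,
Przytycki--Wise and Wang--Yu (see \cite{afw}). So $\Gamma$ has a
free-by-cyclic normal subgroup $\Gamma_0$ of finite index. By Lemma
\ref{pairs}(4), the regular representation of $\Gamma/\Gamma_0$
extends to a unitary representation of $G$. Its image is a finitely
generated linear group, hence residually finite. Therefore $G$ has a
normal subgroup $G_0$ of finite index with
$\Gamma\cap G_0\subset\Gamma_0$. Choose normal subgroups
$G_0\supset G_1\supset\cdots$ of finite indices $d_k$ with trivial
intersection.

Let $(C_k,X_k)$ be the corresponding covers of $(C,X)$. Each $X_k$ is
good, because it maps to the cover given by $\Gamma_0$, to which
Corollary \ref{covers} applies. L\"uck's approximation theorem
\cite{lueck} says that $b_i(C_k)/d_k$ tends to the $i$-th $L^2$-Betti
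number of $C$. The same holds for $X_k$ and $X$, since $\Gamma$
injects in $G$, and the $L^2$-Betti numbers of a knot exterior vanish
\cite{lueck}. Hence
$$r_k:=\dim H_2(C_k,X_k;\Q)\le b_2(C_k)+b_1(X_k)=o(d_k).$$
Remove $r_k$ suitable open 2-cells from $C_k-X_k$ to obtain a
nonsingular pair $(W_k,X_k)$.

Let $a$ be a nondegenerate chain in $U$ and let $b\in C_4(C)$. Let
$a_k$ be the sum of all lifts of $a$. Let $b_k$ be the corresponding
sum for $b$, omitting the simplices that leave $W_k$. A lift of a
simplex of $b$ to the universal cover meets only finitely many open
cells, so only $O(r_k)$ simplices are omitted. Thus
$$d_k|\vol(a)|=|\vol(a_k)|\le v_3\|a_k+\partial b_k\|
\le v_3d_k\|a+\partial b\|+O(r_k).$$
Divide by $d_k$, let $k\to\infty$, and apply Proposition
\ref{reduction}.
\end{proof}

With one band, the equation can be solved by substitution once a
sparse set of its lifts is discarded. Choosing an extremal edge on
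each 2-cell is a device of Helfer and Wise \cite{hw}. The random
cutting below is in the spirit of Poulin and Wr\'obel's work
\cite{pw} on the cost of one-relator groups. Recall that a group is
\emph{locally indicable} if each non-trivial finitely generated
subgroup maps onto $\Z$.

\begin{lemma}\label{cut}
Let $G$ be a countable locally indicable group and $\Phi\subset G$ a
finite non-empty set. There is $g\in\Phi$ with the following property.
For each $\epsilon>0$ there is a random subset $S\subset G$, with
left-invariant law and $\Pr(1\in S)<\epsilon$, which meets every
infinite sequence $h_0,h_1,\dots$ satisfying
$h_i^{-1}h_{i+1}\in g^{-1}\Phi-\{1\}$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $|\Phi|$. If $|\Phi|=1$ there are no such
sequences. Otherwise let $L$ be the subgroup generated by
$\Phi^{-1}\Phi$, and choose a surjection $\phi\colon L\to\Z$. On each
left coset of $L$ it defines a height function, up to an additive
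constant. The set $\Phi$ lies in one coset and the height is not
constant on it. Let $\Phi'$ be the subset where the height is
greatest, and let $m$ be the range of the height on $\Phi$. Choose
$g\in\Phi'$ by induction, with a random set $S'$ for $\epsilon/2$.

Fix an integer $T>2m/\epsilon$. On each left coset of $L$ choose,
uniformly and independently, one of the $T$ maps $\psi$ to $\Z/T$
satisfying $\psi(hl)=\psi(h)+\phi(l)$ for $l\in L$. Put
$S=S'\cup\psi^{-1}\{1,\dots,m\}$. If all but finitely many steps of a
sequence lie in $g^{-1}\Phi'$, it meets $S'$. If not, its height
decreases to $-\infty$ in steps of size at most $m$, and it meets
$\psi^{-1}\{1,\dots,m\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{any}(1)]
Here $G=(\Gamma*\langle x\rangle)/\langle\!\langle r\rangle\!\rangle$,
where $x$ has exponent sum $\pm1$ in $r$. After conjugating $r$ and
replacing $x$ by $x\gamma$ for a suitable $\gamma\in\Gamma$, we may
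assume
$$r=x^{\pm1}\gamma_1x^{\pm1}\gamma_2\cdots x^{\pm1}\gamma_k,
\qquad\gamma_i\ne1.$$
Knot groups are locally indicable \cite{hs}, and $r$ is not a proper
power. By Howie \cite{howie2}, $G$ is then locally indicable, and no
non-empty proper subword of $r$ is trivial in $G$.

Let $\widetilde C$ be the universal cover of $C$, and let $e$ and
$\Delta$ be lifts of the new 1-cell and 2-cell. By Howie's second
statement, $\partial\Delta$ runs once over each of $k$ distinct edges
$ge$, $g\in\Phi$. Translate $\Delta$ so that the element given by
Lemma \ref{cut} is $1$, and let $S$ be the random set of that lemma.

We label each edge $he$ by an element of $\Gamma$. If $h\in S$, the
label is $1$. If $h\notin S$, the label is determined from those of
the edges $hge$, $g\in\Phi-\{1\}$, by requiring that the relation
around $h\Delta$ hold in $\Gamma$. By the choice of $S$ and K\"onig's
lemma, this recursion ends after finitely many steps.

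Fix a loop in $X$ for each element of $\Gamma$, and a null-homotopy
for each $k$-tuple of labels satisfying the relation. We then get a
map
$$q_S\colon\widetilde C-\bigcup_{h\in S}\operatorname{int}(h\Delta)
\longrightarrow X,$$
which is the covering projection on the preimage of $X$. It satisfies
$q_{gS}\circ g=q_S$. For a singular simplex $\sigma$ of $C$ with lift
$\tilde\sigma$, let $Q\sigma$ be the expected value of
$q_S\circ\tilde\sigma$, counted as zero when undefined. This random
simplex takes countably many values, so $Q\sigma$ is an $\ell^1$-chain
in $X$. It is independent of the lift.

The operator $Q$ has norm at most $1$ and fixes chains in $X$. A given
simplex meets the removed cells with probability $O(\epsilon)$. Hence
$\|Q\partial b-\partial Qb\|=O(\epsilon)$ for each fixed
$b\in C_4(C)$. For $a\in C_3(X)$ we obtain
$$\|a+\partial Qb\|\le\|a+\partial b\|+O(\epsilon).$$
Approximating $Qb$ by finite chains and letting $\epsilon\to0$ shows
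that $\|a\|_X\le\|a\|_C$.

Finally, apply Lemma \ref{upper} with $U$ equal to $X$ minus a collar.
Since $X$ retracts to $U$, any fundamental cycle $a$ of $U$ has
$\|a\|_X\ge\|X\|$. Thus $\|X\|\le\|X_K\|+c\|\partial a\|$, and
$\|\partial a\|$ can be arbitrarily small.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
Let $J\le K$ be hyperbolic alternating knots, whose twist-reduced
alternating diagrams have $t_J$ and $t_K$ twist regions. Let $v_8$ be
the volume of the regular ideal octahedron. The volume estimates of
\cite{ast,lackenby} and Theorem \ref{main} give
$$\tfrac12v_8(t_J-2)\le\vol(J)\le\vol(K)\le10v_3(t_K-1).$$
Hence $t_J\le2+5.55\,(t_K-1)$, however many crossings the twist
regions of $K$ contain.
\end{example}

\begin{example}
Let $J$ be a non-trivial knot with Alexander polynomial $1$. Then
$\Gamma'$ is perfect, so it lies in every normal subgroup with PTFA
quotient. The knot is not fibered, so $\Gamma'$ is not locally free
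\cite{ff}. Thus Theorem \ref{group} does not apply. If $J$ is
hyperbolic, Theorem \ref{su2} may apply, and conjecturally always
does. But we have no unconditional proof of the inequality for all
such $J$ and all concordances with two or more bands.
\end{example}

\section{Appendix: Checkerboard Surfaces}\label{appendix}

\begin{lemma}\label{block}
A block surface is thin, with either orientation.
\end{lemma}

\begin{proof}
Let $\T\subset S^2$ be the graph defining the surface $R$. If $\T$ has
at most one edge then $R$ is a disc and there is nothing to prove.
Otherwise each face of $\T$ is bounded by an embedded cycle. Color a
vertex black or white according as the positive side of its disc faces
up or down, and direct the edges from black to white.

The manifold $Y(R)$ deformation retracts to a graph $\Theta$ with one
vertex above $S^2$, one below, and one edge through each face. Since
all twists have the same handedness, $R^+$ passes from above to below
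on the same side of every directed edge $e$. We may assume that it
passes through the face $l(e)$ on the left. Thus $(Y(R),R^+)$ may be
replaced by the mapping cylinder, rel $\T$, of the map $\T\to\Theta$
that sends $e$ to the edge through $l(e)$.

Let $\Lambda$ be the free abelian group on the faces. Take the
$\Lambda$-cover of the cylinder in which the edge through a face $f$
has monodromy $f$. Its components are universal abelian covers. Its
2-cells are squares $(e,\lambda)$, $\lambda\in\Lambda$. If $e$ runs
from $v$ to $w$, then this square has three sides outside the preimage
of $\T$, which we may name
$$(v,\lambda),\qquad(l(e),\lambda),\qquad(w,\lambda+l(e)).$$
We claim that any finite non-empty set $\Sigma$ of squares contains a
square with one of these sides on no other square of $\Sigma$. Granted
this, each finite subcomplex collapses into the union of the
1-skeleton and the preimage of $\T$, and the lemma follows.

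Suppose the claim fails for $\Sigma$. Number the faces
$f_1,f_2,\dots$ so that each after the first shares an edge with an
earlier one. Define $\phi\colon\Lambda\to\Z$ by $\phi(f_k)=-k$. Among
the $\lambda$ that occur in $\Sigma$, choose one with $\phi(\lambda)$
maximal. For each $e$ with $(e,\lambda)\in\Sigma$, draw an arc in
$l(e)$ from the center of that face to the black end of $e$. These
arcs form a plane graph. It has no vertex of valence one, because the
sides $(v,\lambda)$ and $(l(e),\lambda)$ are all shared. So it
contains a simple closed curve $\gamma$, which meets $\T$ only in
black vertices.

Let $f_k$ be the earliest face that $\gamma$ crosses. It does so along
the arcs of two edges $e=vw$ and $e'=v'w'$. These vertices occur on
$\partial f_k$ in the cyclic order $v,w,v',w'$, so $w$ and $w'$ lie on
opposite sides of $\gamma$.

The side $(w,\lambda+f_k)$ lies on a second square
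$(e'',\lambda'')\in\Sigma$. The edge $e''$ ends at $w$, and if
$f_j=l(e'')$ then $\lambda''+f_j=\lambda+f_k$. We have $j\ne k$, since
$e$ is the only edge ending at $w$ with $f_k$ on its left. The
maximality of $\phi(\lambda)$ now gives $j<k$. So the open face $f_j$
misses $\gamma$ and lies on the same side of $\gamma$ as $w$. In the
same way, some face earlier than $f_k$ lies on the same side as $w'$.
But the open faces $f_1,\dots,f_{k-1}$ and the open edges between them
form a connected set that misses $\gamma$. This is a contradiction.
\end{proof}

\end{document}
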